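# The tautological equations of genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Pixton's 3-spin relations are all the tautological equations in the Chow ring of $\overline{\mathcal M}_{2,n}$ for $n\le 13995$. In the same range we determine exactly when Y.-P. Lee's invariance conjecture holds. Both results extend to all $n$ under Maeda's conjecture. Unconditionally and for all $n$, the cycle map on $R^r(\overline{\mathcal M}_{2,n})$ fails to be injective exactly when $9\le r\le n-5$. In particular, the tautological rings in Chow and in cohomology are different.

## 1. Introduction

Coefficients are rational unless indicated. Write $\overline M_n=\overline{\mathcal M}_{2,n}$, and let $M_n^{ct}\supset M_n^{rt}$ be the compact type and rational tails loci. Let $\widetilde R^*$ be the strata algebra modulo Pixton's 3-spin relations [Pi]. These relations form ideals stable under pullback and pushforward by forgetful and gluing maps. They hold in cohomology [PPZ] and in Chow [J]. So there are surjections
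$$\widetilde R^r\twoheadrightarrow R^r\twoheadrightarrow RH^r\subset H^{2r}.$$

Lee's invariance conjecture [Lee, Conjecture 2] says that a class in $R^r(\overline{\mathcal M}_{g,n})$, with $r<3g-3+n$, is zero if it is killed by all his operators $\mathfrak r_l$. When it holds, the solutions of the invariance equations are exactly the tautological equations.

### Previous results

* Arcara and Lee [AL] proved the invariance conjecture, and derived all the equations, for $(g,n,r)=(2,1,2),(2,2,2),(2,3,2)$. Faber, Shadrin and Zvonkine [FSZ] interpreted the $\mathfrak r_l$ as restrictions to the boundary.
* Bergström and Wennink [BW] verified that the 3-spin relations are complete on $\overline M_n$ for $n\le4$, and on certain invariant parts for $n=5,6$. For arbitrary $n$, completeness was known in codimension $\le1$ and dimension $\le 2$; see [CLS].
* Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt [CKPPPS] found a nonzero class $\mathsf Q\in\widetilde R^9(\overline M_{14})$ that vanishes in cohomology. They ask whether it vanishes in Chow, and show that a conjecture of Harder implies that it does not. They also mention proposed, unverified crystalline computations to this effect. Finally, they ask whether $\widetilde R=R=RH$ when $g+n<16$.

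### New results

Let $s_{2k}=\dim S_{2k}(\mathrm{SL}_2(\mathbb Z))$, and consider the following statement.

**H($k$).** Every Galois orbit of normalized eigenforms in $S_{2k}(\mathrm{SL}_2(\mathbb Z))$ contains an $f$ with $\operatorname{ord}_{s=k}L(f,s)\le1$.

By Lemma 2.1, H($k$) is true for $k<7000$, and Maeda's conjecture implies it for all $k$.

Let $C$ be a smooth genus two curve and $C[n]$ its Fulton–MacPherson space. Let $\mathbb V_\lambda$ be the irreducible representations of $\mathrm{Sp}=\mathrm{Sp}_4$. Throughout, put
$$m=\min(r,\;n+4-r).$$

**Theorem A.**

1. If $m\le8$, then $\widetilde R^r(\overline M_n)=R^r(\overline M_n)=RH^r(\overline M_n)$. This covers all $r$ when $n\le13$.
2. If $m\ge9$, then $R^r(\overline M_n)\to H^{2r}(\overline M_n)$ is not injective.
3. Suppose H($k$) holds for all $k\le m$, which is automatic if $n\le13995$ or $r<7000$. Then $\widetilde R^r(\overline M_n)=R^r(\overline M_n)$, and the kernel of the cycle map has dimension
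$$\sum_{k\ge 9\text{ odd}}s_{2k}\cdot\dim\operatorname{Hom}_{\mathrm{Sp}}\big(\mathbb V_{k-2,k-2},H^{2r-4}(C[n])\big).$$

**Theorem B.** Let $r<n+3$ and assume the hypothesis of Theorem A(3). The invariance conjecture holds for $(2,n,r)$ except in the following cases, where it fails:

* $r=n+2$ and $n\ge1$;
* $k=n+4-r$ satisfies $k\le r$, and $k=9$ or $k\ge11$.

**Theorem C.** For all $n$, $\widetilde R^*(M_n^{ct})=R^*(M_n^{ct})=RH^*(M_n^{ct})$.

Theorem A(3) shows that **$\mathsf Q\ne0$ in Chow**. By [CKPPPS, Theorem 1.7(ii)], it follows that $R^*(\overline{\mathcal M}_{g,n})\to RH^*(\overline{\mathcal M}_{g,n})$ is not injective whenever $g\ge2$ and $g+n\ge16$. Theorem A(1) answers their other question in genus two. We do not prove Harder's conjecture, which concerns the Abel–Jacobi class of $\mathsf Q$.

Finding relations through the weight filtration follows Getzler and Petersen [P1]. The role of $H^3(\mathcal A_2,\mathbb V_{7,7})$ appears in [CKPPPS]. The idea of reading $L'(f,k)$ from the constant term of an Eisenstein series is Harder's [Ha]. Our main new step is Section 6. There a hypothetical rational equivalence produces, for each prime $p$, a $p$-unit whose logarithm is computed by that constant term.

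## 2. Results used

Let $A=\mathcal A_2=\mathcal M_2^{ct}$, let $B=A\smallsetminus\mathcal M_2$, and let $\pi:M_n^{ct}\to A$ be the forgetful map. We also view $\mathbb V_\lambda$ as a variation of Hodge structure of weight $|\lambda|$ on $A$. Put $V_a=\mathbb V_{a,a}(a)$, which has weight $0$. The *pure part* of a cohomology group is its lowest possible weight.

**(I1)** In genus $0$ and $1$, $\widetilde R^*=R^*=H^{\rm even}$ on $\overline{\mathcal M}_{g,n}$. The rings $\widetilde R^*(\mathcal M_{1,n}^{ct})$ and $RH^*(M_n^{rt})$ restrict isomorphically onto the monodromy invariants in the cohomology of a fibre over $\mathcal M_{1,1}$, respectively $\mathcal M_2$. See [K], [P1], [CLS, §3], [P3, §3].

**(I2)** The map $\widetilde R^*(\overline M_n)\to H^*(\overline M_n)$ is injective for $n\le4$, and on $\mathfrak S_2^3$-invariants for $n=6$. This is the computer calculation [BW, Proposition 5.2].

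The same then holds on $M_n^{ct}$ and $M_n^{rt}$. Indeed, a class vanishing there is pushed forward from the even cohomology of the removed divisors, which is tautological for these $n$.

**(I3)** [P3, §§2–3] We have $R\pi_*\mathbb Q\cong\bigoplus_q(\mathbb A^q\oplus\mathbb B^q)[-q]$. Here $\mathbb A^q$ is a sum of Tate twists of the $\mathbb V_\lambda$, and $\mathbb B^q$ is a variation on $B$; both are pure of weight $q$. The summands $H^*(B,\mathbb B^q)$ of $H^*(M_n^{ct})$ are pushed forward from the divisors $\mathcal M^{ct}_{1,i}\times\mathcal M^{ct}_{1,n+2-i}$.

**(I4)** The following come from [P2, Theorem 2.1], by duality, and from [P3]. We have $H^*(A,\mathbb Q)=\mathbb Q\oplus\mathbb Q(-1)[-2]$. For $\lambda\neq0$:

* $H^i(A,\mathbb V_\lambda)=0$ unless $|\lambda|$ is even and $i\in\{2,3,4\}$.
* $H^2(A,\mathbb V_\lambda)$ and $H^0(B,\mathbb V_\lambda)$ vanish unless $\lambda=(a,a)$ with $a$ even. In that case they are pure, of dimensions $s_{2a+4}$ and $1$, and the Gysin map between them is injective unless $a=2$.
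* $\mathrm{gr}^W_{|\lambda|+4}H^3(A,\mathbb V_\lambda)=0$ unless $\lambda=(a,a)$. The dimension of
$$N_k:=\mathrm{gr}^W_4H^3(A,V_{k-2})$$
is the number of normalized cusp eigenforms of weight $2k$ with $L(f,k)=0$. For odd $k$ this is $s_{2k}$.
* The pure part of $H^4(A,\mathbb V_\lambda)$ vanishes unless $\lambda=(k-2,k-2)$ with $k$ even and $N_k\ne0$.

We use mixed Hodge modules [Sa], relative Chow correspondences [CH], and the standard compatibility of regulators with products, localization and proper pushforward.

**Lemma 2.1.** H($k$) holds if the eigenforms of weight $2k$ form at most one Galois orbit. In particular it holds for $k<7000$. For even $k$, H($k$) implies $N_k=0$.

*Proof.* The completed $L$-function of $\phi\in S_{2k}$ is
$$\int_1^\infty\phi(iy)\big(y^s+(-1)^ky^{2k-s}\big)\frac{dy}y.$$
If $S_{2k}\ne0$, it contains a form $\phi=\Delta E_4^j$ for $k$ even, or $\phi=\Delta E_6E_4^j$ for $k$ odd. In both cases $\phi(iy)>0$ for $y>1$. So the value, respectively the derivative, at $s=k$ is positive. By linearity it is nonzero for some eigenform.

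There is at most one orbit in each weight below $14000$, by the computation [GM]. For even $k$, the vanishing of $L(f,k)$ is Galois invariant [Sh], and the order of vanishing is even. ∎

## 3. Compact type

The following is Tavakol's presentation [T], lifted to $\widetilde R$.

**Proposition 3.1.** Restriction to a fibre is an isomorphism $\widetilde R^*(M_n^{rt})\to H^*(C[n])^{\mathrm{Sp}}$.

*Proof.* Let $D_I$ be the rational tail divisors and $d_{ij}=\sum_{I\ni i,j}D_I$. Let $o_i$ be half the pullback of $\psi$ from $\overline M_1$ along the $i$th marking, and put $\theta_{ij}=d_{ij}-o_i-o_j$. By (I1), the vanishing of the positive degree $\kappa$ classes on $\mathcal M_2$, and the usual comparison formulas, the $o_i$ and $D_I$ generate $\widetilde R^*(M_n^{rt})$.

By the fundamental theorems of invariant theory, $H^*(C^n)^{\mathrm{Sp}}$ is generated by the $o_i$ and $\theta_{ij}$, subject to
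$$o_i^2=o_i\theta_{ij}=0,\quad\theta_{ij}^2=-4o_io_j,\quad\theta_{ij}\theta_{il}=o_i\theta_{jl},\quad\sum\theta_{i_1i_2}\theta_{i_3i_4}\theta_{i_5i_6}=0.$$
The last sum runs over the 15 matchings of any six indices. Each relation is pulled back from $n\le3$, or from an $\mathfrak S_6$-invariant relation with $n=6$. By (I1) and (I2), they hold in $\widetilde R^*(M_n^{rt})$.

By [FM], $H^*(C[n])$ is the quotient of $H^*(C^n)[D_I]$ by three kinds of relations:

* $d_{ij}=\sum_{I\ni i,j} D_I$;
* $D_ID_J=0$ when $I,J$ are neither nested nor disjoint;
* $\alpha D_I=0$ when $\alpha$ vanishes on the $I$th diagonal.

Since $\mathrm{Sp}$ is reductive, the invariant ring has the same presentation over $H^*(C^n)^{\mathrm{Sp}}$. The first two kinds hold in the strata algebra. The third holds in $\widetilde R$ by the projection formula and the preceding paragraph.

We obtain a surjection $H^*(C[n])^{\mathrm{Sp}}\to\widetilde R^*(M_n^{rt})$ whose composite with restriction is the identity. ∎

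**Proof of Theorem C.** Let $\Delta_1=\pi^{-1}(B)$, a normal crossing divisor, and let $\Delta_1^{(j)}$ be its normalized codimension $j$ strata. Let $\mathcal H^q$ be the $q$th cohomology sheaf of $i_B^!R\pi_*\mathbb Q$. By (I3) it is pure of weight $q$.

The fibrewise weight spectral sequence therefore presents $\mathcal H^{2r}$ as the cokernel of the alternating Gysin map from the fibre cohomology of $\Delta_1^{(2)}$ to that of $\Delta_1^{(1)}$. These local systems are semisimple, so the presentation survives taking invariants. By (I1), the invariants are tensor products of the rings $\widetilde R$ at the vertices. Gluing thus defines a map
$$H^0(B,\mathcal H^{2r})\to\widetilde R^r(M_n^{ct}).$$
The source is spanned by the classes of decorated strata in $\Delta_1$, and each such class is sent to the same decorated stratum. Consider the composite
$$\delta':H^{2r-1}(M_n^{rt})\xrightarrow{\partial}H^{2r}_{\Delta_1}(M_n^{ct})\to H^0(B,\mathcal H^{2r})\to\widetilde R^r(M_n^{ct}).$$
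By Proposition 3.1, a homologically trivial element of $\widetilde R^r(M_n^{ct})$ is a combination of decorated strata in $\Delta_1$. Hence it lies in the image of $\delta'$. We show that $\delta'=0$.

The image of a class in a stalk of $\mathcal H^{2r}$ depends only on its restriction over a small ball minus $B$. That base is homotopic to a circle, so $\delta'$ kills classes of Leray degree $\ge2$. Also $H^0(\mathcal M_2,\mathbb A^{2r-1})=0$. So $\delta'$ factors through $H^1(\mathcal M_2,\mathbb A^{2r-2})$. By (I4) and the Gysin sequence, only $\mathbb V_{2,2}$ contributes to this group, and the group has weight $2r$.

Suppose $n=4$, and lift a class of this group to $w\in W_{2r}H^{2r-1}(M_4^{rt})$. Then $\partial w$ comes from the cohomology of the compactified components of $\Delta_1$, which is tautological. So $\partial w$ is the class of a homologically trivial combination of decorated strata. Hence $\delta'(w)=0$ by (I2).

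For general $n$, let $q_1:M_{n+4}^{ct}\to M_4^{ct}$ and $q_2:M_{n+4}^{ct}\to M_n^{ct}$ forget complementary sets of markings. For tautological $\beta$, consider the operator $q_{2*}(\beta\cdot q_1^*(-))$. It commutes with $\delta'$, because it is a correspondence over $A$ and the formulas of the strata algebra hold with supports.

These operators induce every equivariant map $H^*(C[4])\to H^*(C[n])$: pull back its Künneth class along the birational map $C[n+4]\to C[4]\times C[n]$ and apply Proposition 3.1. Since $\mathbb V_{2,2}\subset H^4(C[4])$, their images span $H^1(\mathcal M_2,\mathbb A^{2r-2})$. Hence $\delta'=0$. ∎

## 4. An upper bound for the remaining relations

Put
$$\mathcal K^r_n=\ker\big(\widetilde R^r(\overline M_n)\to H^{2r}(\overline M_n)\big),\qquad \mathsf M_k=\operatorname{Hom}_{\mathrm{Sp}}\big(V_{k-2},H^{2r-4}(C[n])\big).$$
For even $q$, the representation $\mathbb V_{a,a}$ occurs in $H^q(C[n])$ exactly when $2a\le q\le2n-2a$. Necessity follows from degrees and Poincaré duality. For sufficiency, multiply $H^1(C)^{\otimes2a}$ by point classes. Thus, for $k\ge2$, we have $\mathsf M_k\ne0$ exactly when $k\le m$.

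Let $\Delta_0=\overline M_n\smallsetminus M_n^{ct}$. The group $W_{2r}H^{2r}_{\Delta_0}(\overline M_n)$ is the cokernel of the alternating Gysin map from the normalized codimension two strata of $\Delta_0$ to its normalization. These spaces have at most one genus one vertex, and all their other vertices have genus zero.

By (I1), gluing therefore defines a map from this cokernel to $\widetilde R^r(\overline M_n)$, sending each decorated stratum to itself. Composing with the connecting map gives
$$\delta:\mathrm{gr}^W_{2r}H^{2r-1}(M_n^{ct})\to\mathcal K_n^r.$$
By Theorem C, $\delta$ is surjective.

**Proposition 4.1.** The restriction of $\delta$ to the last step of the Leray filtration,
$$\delta:\ \mathrm{gr}^W_{2r}H^3(A,\mathbb A^{2r-4})=\bigoplus_{k\le m}N_k\otimes\mathsf M_k\longrightarrow\mathcal K^r_n,$$
is surjective.

*Proof.* By (I3) and (I4), this step has a complement pushed forward from the spaces $\mathcal M^{ct}_{1,i}\times\mathcal M^{ct}_{1,i'}$. By strictness, it suffices to consider the pushforward of a class $w\in W_{2r-2}H^{2r-3}$ of such a product.

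By (I1), $\partial w$ is the class of a combination of decorated boundary strata of $\overline{\mathcal M}_{1,i}\times\overline{\mathcal M}_{1,i'}$. This combination is homologically trivial, so it is zero in $\widetilde R\otimes\widetilde R$, again by (I1). Pushforward commutes with $\partial$, so $\delta$ kills the complement. ∎

## 5. Eisenstein classes

Fix an odd $k\ge9$, and put $a=k-2$ and $V=V_a$. By (I4),
$$H^2(A,V)=0.\tag{1}$$
Let $j:A\to A^*=A\sqcup\mathcal A_1\sqcup\{\infty\}$ be the Satake compactification, and put $O=A^*\smallsetminus\{\infty\}$. Write $H_{\mathcal H}$ for real absolute Hodge cohomology. The letters $f,f'$ denote normalized eigenforms in $S_{2k}$.

### 5.1 Differential forms

Smooth $V$-valued forms are bigraded by total Hodge type, and $d=d'+d''$. Put $J=i(d'-d'')$. Forms of moderate growth compute $Rj_*V$, and rapidly decreasing forms compute $j_!V$, compatibly with real structures and Hodge filtrations [Bo], [Hs]. Growth conditions always include all derivatives.

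A class in $H^3_{\mathcal H}(A,V(2))$ thus gives a pair $(\omega,g)$ of moderate growth, where $\omega\in\mathrm{Fil}^2$ is a closed 3-form, $g$ is a real 2-form, and $dg=\operatorname{Im}\omega$. The pair is defined up to coboundaries
$$(d\vartheta,\ \operatorname{Im}\vartheta+d\eta),\qquad\vartheta\in\mathrm{Fil}^2,\quad\eta\text{ real}.$$
By (1) and strictness, $[\omega]$ determines the pair up to coboundaries. A class in $H^3_{\mathcal H}(O,j_!V(2))$ gives a pair that decreases rapidly along $\mathcal A_1$.

### 5.2 A form at the cusp

Write $\Omega=X+iY$ in Siegel space. Put $t=\sqrt{\det Y}$, and define $\tau=x+iy$ and $u$ by
$$Y=\frac ty\begin{pmatrix}|\tau|^2&x\\x&1\end{pmatrix},\qquad u=\begin{pmatrix}\tau^2&\tau\\\tau&1\end{pmatrix}.$$
Give the symmetric $2\times 2$ matrices the bilinear form with $(S,S)=2\det S$. Then $(u,u)=(u,Y)=0$ and $(u,\bar u)=-4y^2$.

In the orthogonal model, $V_1=\mathbb Qv_+\oplus\mathrm{Sym}_2\oplus\mathbb Qv_-$, with $v_\pm$ a hyperbolic pair. Its Hodge line is spanned by $v_-+\Omega-(\det\Omega)v_+$. The representation $V$ is the harmonic part of $\mathrm{Sym}^aV_1$. The Siegel parabolic $P$ acts as follows:

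* Translation by $S'$ fixes $v_+$ and sends $S$ to $S-(S,S')v_+$.
* An element $\gamma\in\mathrm{GL}_2$ acts by $\Omega\mapsto\gamma\Omega\gamma^{\mathsf T}$, $S\mapsto\gamma S\gamma^{\mathsf T}/\det\gamma$ and $v_\pm\mapsto(\det\gamma)^{\pm1}v_\pm$.

The vector $\tilde u=u-(u,X)v_+$ is isotropic. It is orthogonal to the Hodge line and its conjugate, so it has type $(0,0)$. For holomorphic $\phi$, define
$$\varepsilon_\phi=\phi(\tau)\,d\tau\wedge(u,dX)\otimes\tilde u^a,\qquad e_\phi=\varepsilon_\phi+\overline{\varepsilon_\phi}.$$

**Lemma 5.1.** The real form $e_f$ is $P(\mathbb Z)$-invariant, closed, and of type $(1,1)$. Moreover $\partial\bar\partial t\wedge e_f=0$.

*Proof.* Translation invariance is immediate. Invariance under $\mathrm{SL}_2(\mathbb Z)$ holds because $u^{a+1}d\tau$ has weight $-2a-4=-2k$. The element $\mathrm{diag}(1,-1)$ sends $\tau$ to $-\bar\tau$. Since $f$ has real coefficients, it pulls $\varepsilon_f$ back to $(-1)^{a+1}\overline{\varepsilon_f}=\overline{\varepsilon_f}$.

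The form is closed because $du$ and $d\tilde u$ lie in the ideal generated by $d\tau$ and $(u,dX)$.

Differentiating $(u,Y)=0$ gives $(u,dY)=-2it\,d\tau$. So $\varepsilon_f$ is a function times
$$(u,d\Omega)\wedge(u,d\bar\Omega)\otimes\tilde u^a,$$
which has type $(1,1)$.

Finally, the Hessian of $t=\sqrt{(Y,Y)/2}$ is proportional to the bilinear form on $Y^\perp=\langle u,\bar u\rangle$. Hence every term of $\partial\bar\partial t$ contains $(u,d\Omega)$ or $(u,d\bar\Omega)$. ∎

### 5.3 The Eisenstein series

Put
$$E_f(s)=\sum_{\gamma\in P(\mathbb Z)\backslash\mathrm{Sp}_4(\mathbb Z)}\gamma^*(t^se_f).$$

**Lemma 5.2.** The meromorphic continuation of $E_f(s)$ is holomorphic at $s=1$. The real $(1,1)$-form $E_f=E_f(1)$ satisfies $d'd''E_f=0$. Its constant term along $P$ is $(t+c_f)e_f$, where
$$c_f\ne0\iff L'(f,k)\ne0.$$
The difference $E_f-(t+c_f)e_f$ decreases rapidly on Siegel sets. In particular $E_f$ decreases rapidly along $\mathcal A_1$.

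*Proof.* Work on $\mathrm{PGSp}_4=\mathrm{SO}(3,2)$, where $P$ has Levi factor $\mathrm{GL}_1\times\mathrm{PGL}_2$ and $\rho_P=3/2$. The norm of $t^se_f$ scales as $t^{s+1}$. So its components lie in the normalized induction of $|\cdot|^{s-1/2}\otimes\pi_f$.

The components of $\varepsilon_f$ have degree $a+2=k$ in the isotropic vector $u$. They therefore lie in the $\mathrm{SO}(3)\times\mathrm{SO}(2)$-type $(k,0)$. The $\mathrm{SO}(2)$-weights of $\pi_{f,\infty}$, as a representation of $\mathrm{SO}(2,1)$, are $\pm k,\pm(k+1),\dots$. By Frobenius reciprocity, $(k,0)$ is the minimal type of the induced representation and has multiplicity one.

Langlands' formula [La] now gives the constant term $\big(t^s+c_f(s)t^{1-s}\big)e_f$, where
$$c_f(s)=c_\infty(s)\,\frac{L(f,k+s-1)\,\zeta(2s-1)}{L(f,k+s)\,\zeta(2s)}$$
and $c_\infty(s)$ is the scalar by which the archimedean intertwining operator acts on the minimal type.

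That operator converges for $\operatorname{Re}s>1/2$, because $\pi_{f,\infty}$ is tempered. Its image is the Langlands quotient, which contains the minimal type [V]. So $c_\infty(1)\neq0$. Since $k$ is odd, $L(f,k)=0$, and therefore
$$c_f:=c_f(1)=\frac{c_\infty(1)\,L'(f,k)}{2\,\zeta(2)\,L(f,k+1)}.$$

The poles of a cuspidal Eisenstein series are those of its constant terms [MW, IV]. So every level one Eisenstein series attached to this induced representation, of any archimedean type, is holomorphic at $s=1$. By Lemma 5.1,
$$d'd''(t^se_f)=s(s-1)\,t^s\,\partial\log t\wedge\bar\partial\log t\wedge e_f.$$
Thus $d'd''E_f(s)$ is $s(s-1)$ times such a series, and it vanishes at $s=1$.

The constant terms along the Klingen and Borel subgroups vanish because $f$ is cuspidal. The decay statement follows from [MW, I.2.12]. ∎

Put $\omega_f=2i\,d'E_f$. It is closed and lies in $\mathrm{Fil}^2$. Also $\operatorname{Im}\omega_f=dE_f$ and $\operatorname{Re}\omega_f=JE_f$. So $(\omega_f,E_f)$ is a pair as in §5.1.

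### 5.4 A pairing at one cusp

Let $p$ be a prime or $1$, and put $h=\mathrm{diag}(p,1,p^{-1},1)\in\mathrm{Sp}_4(\mathbb Q)$. Let $A'$ be the quotient of Siegel space by $\mathrm{Sp}_4(\mathbb Z)\cap h^{-1}\mathrm{Sp}_4(\mathbb Z)h$. Define $p_1,p_2:A'\to A$ by $\Omega\mapsto\Omega$ and $\Omega\mapsto h\Omega$. The element $h$ identifies $p_2^*V$ with $p_1^*V$. From §5.2,
$$h^*t=pt,\qquad h^*e_f=p^{k+1}e_{f(p\tau)}.$$

Let $c$ be the standard zero-dimensional cusp of $A'$. Its stabilizer consists of all integral translations, extended by $\Gamma_0(p)$ and $\mathrm{diag}(1,-1)$. Let $\chi(Y)$ be a cutoff function of moderate growth, equal to $1$ near $c$ and supported in a small neighbourhood of $c$.

Contract coefficients using the symmetric form on $V$. Since $Jt=(Y,dX)/2t$, the form $Jt\wedge\varepsilon_\phi\wedge\overline{\varepsilon_{\phi'}}$ is a nonzero constant times $\phi\,\overline{\phi'}\,y^{2k-2}\,dx\,dy\,d^3X$. The trace of $f'(p\tau)$ from $\Gamma_0(p)$ to level one is $p^{1-2k}a_p(f')f'$. Integrating first in $t$ gives
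$$\int_{A'}d\chi\wedge Jt\wedge e_f\wedge h^*e_{f'}=\kappa_0\,p^{2-k}a_p(f')\,\langle f,f'\rangle.\tag{2}$$
Here $\langle\,,\rangle$ is the Petersson product, and $\kappa_0\ne0$ depends only on $k$.

**Lemma 5.3.** The classes $[\omega_f]$ lie in $W_4$ and give a basis of $N_k\otimes\mathbb R$. The map $H^3(O,j_!V)\to H^3(A,V)$ is an isomorphism on their generalized Hecke eigenspaces. Each $[\omega_f]$ lifts, through this isomorphism, to a class $\gamma_f\in H^3_{\mathcal H}(O,j_!V(2))$.

*Proof.* The kernel and cokernel of the map are subquotients of the cohomology of the Klingen boundary. The infinitesimal character of $V$ is $(a+2,a+1)$. By Kostant's theorem, every Hecke eigensystem in that boundary cohomology has $\ell^{a+1}$ or $\ell^{a+2}$ among its standard Satake parameters at a prime $\ell$. The standard parameters of $E_f$ have absolute values $1$ and $\ell^{\pm1/2}$. This proves the isomorphism.

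Next consider the exact sequence
$$H^3_c(A,V)\to H^3(O,j_!V)\to H^4_{\{\infty\}}(A^*,j_!V).$$
The first group has weights $\le3$. The last is dual to $H^2(i_\infty^*Rj_*V)(3)$.

Let $\mathfrak n$ be the Lie algebra of the unipotent radical of $P$. By Kostant's theorem, $H^1(\mathfrak n,V)$ and $H^2(\mathfrak n,V)$ both restrict to $\mathrm{Sym}^{2a+2}$ on $\mathrm{SL}_2$. Hence
$$H^2(i_\infty^*Rj_*V)=H^1\big(\mathrm{GL}_2(\mathbb Z),H^1(\mathfrak n,V)\big).$$
This has weight $2$ by [BuW]: the space $H^1(\mathfrak n,V)$ is spanned by the $(u,dX)\otimes\tilde u^a$, where $dX$ has weight $2$ and $u$ has weight $0$. So $H^3(O,j_!V)$ has weights $\le4$.

The Hecke eigenclass $[\omega_f]=[JE_f]$ is real and lies in $\mathrm{Fil}^2$. Its lift to $H^3(O,j_!V)$ is therefore a real Hodge class of type $(2,2)$, and so comes from absolute Hodge cohomology.

For linear independence, take $p=1$. By Stokes' theorem, $\int d\chi\wedge JE_f\wedge e_{f'}$ depends only on $[JE_f]$ and not on $\chi$. Replace $\chi(Y)$ by $\chi(Y/T)$ and let $T\to\infty$. By Lemma 5.2 and (2), the integral equals $\kappa_0\langle f,f'\rangle$. So the $[\omega_f]$ are independent.

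Real Hodge classes of type $(2,2)$ inject into $\mathrm{gr}_4^W$, and $\dim N_k=s_{2k}$. Hence they form a basis. ∎

Let $O'$ be the Satake compactification $A'^*$ minus its zero-dimensional cusps. Define
$$\{\,,\}_c:\ H^3_{\mathcal H}(O',j_!V(2))\times H^3_{\mathcal H}(A',V(2))\to H^6_{\mathcal H}(O',j_!\mathbb R(4))\to H^1_{\mathcal H}(\mathrm{pt},\mathbb R(1))=\mathbb R.$$
The first arrow is cup product. The second is the connecting map to cohomology supported at the cusps, followed by projection to $c$ and the trace.

**Proposition 5.4.** There is $\kappa\ne0$, independent of $p$, such that
$$\{p_1^*\gamma_f,p_2^*\gamma_{f'}\}_c=\kappa\,(p-1)\,p^{2-k}\,a_p(f)\,c_f\,\langle f,f'\rangle.$$

*Proof.* On a threefold, scalar forms in $\mathrm{Fil}^4$ vanish. So the product of two pairs $(\omega,g)$ and $(\omega',g')$ is represented by a closed real 5-form. Up to a universal nonzero constant, the pairing is
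$$\int_{A'}d\chi\wedge\big(g\wedge\operatorname{Re}\omega'-\operatorname{Re}\omega\wedge g'\big).$$

Suppose one pair decreases rapidly along the Klingen boundary. Then the other may be changed by a coboundary of moderate growth. Indeed, modulo exact forms the bracket changes by a term of the form $\pm\operatorname{Im}(\omega\wedge\vartheta)$, and $\omega\wedge\vartheta\in\mathrm{Fil}^4=0$.

By (1), we may thus replace the second pair by $p_2^*(\omega_{f'},E_{f'})$. This pair also decreases rapidly along the Klingen boundary. So we may then replace the first pair by $p_1^*(\omega_f,E_f)$.

Now use $\chi(Y/T)$ and let $T\to\infty$. By Lemma 5.2, only the constant terms $g=(t+c_f)e_f$ and $g'=(pt+c_{f'})h^*e_{f'}$ contribute. For these,
$$g\wedge Jg'-Jg\wedge g'=(p\,c_f-c_{f'})\,Jt\wedge e_f\wedge h^*e_{f'}.$$
Apply (2) and the orthogonality of distinct eigenforms. ∎

## 6. Nonvanishing in the Chow group

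Choose a basis of $\mathsf M_k$ for each odd $k\ge9$, and list all these vectors as $\varphi_i\in\mathsf M_{k_i}$.

**Proposition 6.1.** Let $x=\sum_ix_i\otimes\varphi_i$ with $x_i\in N_{k_i}$, and write $x_i=\sum_fx_{i,f}[\omega_f]$. If $\delta(x)$ vanishes in $\mathrm{CH}^r(\overline M_n)$, then $x_{i,f}\,L'(f,k_i)=0$ for all $i$ and $f$.

*Proof.* Write $\overline M=\overline M_n$ and $U=M_n^{ct}$. Let $F\subset\overline M$ be the preimage of $\infty\in A^*$. It is the union of the strata whose vertices all have genus zero.

**Step 1. A cycle supported on $F$.** By (I3), $\varphi_i$ is induced by a morphism
$$\iota_i:V_{k_i-2}(2)[3]\to R\pi_*\mathbb Q(r)[2r-1].$$
Put
$$\gamma=\sum_{i,f}x_{i,f}\,\iota_i(\gamma_f)\in H_{\mathcal H}^{2r-1}\big(\overline M\smallsetminus F,\ \Delta_0\smallsetminus F;\ \mathbb R(r)\big).$$
We also regard $\gamma$ as a class on $\overline M\smallsetminus F$, with boundary $\partial\gamma\in H^{2r}_{\mathcal H,F}(\overline M,\mathbb R(r))$.

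If a real mixed Hodge structure $H$ has weights $\ge-1$, then $\mathrm{Ext}^1(\mathbb R,H)=0$. Since $H^q_F(\overline M)$ has weights $\ge q$, the class $\partial\gamma$ is determined by its Betti class in $W_{2r}H^{2r}_F(\overline M)$.

This Betti class is rational. Indeed, the sum of the eigenspaces in Lemma 5.3 is defined over $\mathbb Q$, the $x_i$ are rational, and $\partial$ kills $W_{2r-1}$.

By [K], $W_{2r}H^{2r}_F(\overline M)$ is spanned by strata. So $\partial\gamma=\mathrm{cl}_F(Z)$ for a rational combination $Z$ of strata in $F$. By the definition of $\delta$, the cycle $Z$ represents $\delta(x)$.

By hypothesis $Z$ is rationally trivial. Since coefficients are rational, it is so already over $\mathbb Q$. Localization gives a higher Chow class
$$\xi\in H^{2r-1}_{\mathcal M}\big((\overline M\smallsetminus F)_{\mathbb Q},\mathbb Q(r)\big),\qquad\partial\xi=Z.$$

**Step 2. A correspondence.** Fix an index $i_0$, and put $k=k_{i_0}$ and $V=V_{k-2}$. There is a relative Chow correspondence over $A$, defined over $\mathbb Q$, whose realization
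$$\rho:R\pi_*\mathbb Q(r)[2r-1]\to V(2)[3]$$
satisfies $\rho\iota_{i_0}=\mathrm{id}$ and $\rho\iota_i=0$ for $i\ne i_0$.

To construct it, note that $V$ is cut out of a power of the universal abelian surface by an algebraic projector, by [DM] and invariant theory. Over $\mathcal M_2$, algebraic correspondences split $H^*(C[n])$ into twists of tensor powers of $H^1(C)=H^1(\operatorname{Jac}C)$. Equivariant maps between these tensor powers are generated by permutations and the symplectic form, so they are algebraic.

Take a cycle inducing the desired map over $\mathcal M_2$, take its closure over $A$, and compose with the projector. Each $\rho\iota_i$ is a map of local systems, so it is determined over $\mathcal M_2$.

Now fix a prime $p$ and take $A'$ as in §5.4. Compose two copies of $\rho$ with the quasi-isogeny $h$ and the pairing on $V$. This gives a cycle $\Theta$ of dimension $2r-1$ on $U\times_{A,p_1}A'\times_{p_2,A}U$, which induces the pairing $(v,w)\mapsto(p_1^*\rho v,\,p_2^*\rho w)$ over $A'$.

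The compactifications $A^*$ and $A'^*$, the maps $p_1,p_2$, and the Torelli map extend over $\mathbb Z[1/p]$. The zero-dimensional cusps remain disjoint there [FC, V.2]. The standard cusp $c$ is rational, because the level group of $A'$ in $\mathrm{GSp}_4(\widehat{\mathbb Z})$ contains the diagonal torus.

Cover the closure of each component of $\Theta$, generically finitely, by a projective flat $\mathbb Z[1/p]$-scheme with smooth generic fibre,
$$W\to\overline M\times_{A^*}A'^*\times_{A^*}\overline M.$$
Choose $m_W\in\mathbb Q$ so that $\sum m_W[W]$ pushes forward to the closure of $\Theta$. Let $q_1,q_2:W\to\overline M$ be the projections. Then $q_1^{-1}F=q_2^{-1}F=:W_\infty$. The preimage $W_c$ of $c$ is open and closed in $W_\infty$.

**Step 3. A symbol.** For $v,w\in H^{2r-1}(\overline M\smallsetminus F,r)$, define
$$\sigma(v,w)=\sum_Wm_W\operatorname{tr}_W\partial_c(q_1^*v\cup q_2^*w)\in H^1(\mathrm{pt},1),$$
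where $\partial_c$ is the composite
$$H^{4r-2}(W\smallsetminus W_\infty,2r)\to H^{4r-1}_{W_\infty}(W,2r)\to H^{4r-1}_{W_c}(W,2r)\to H^{4r-1}(W,2r).$$
This is a higher-dimensional tame symbol. It is defined compatibly in motivic, absolute Hodge and $\ell$-adic cohomology. In particular we obtain
$$\sigma(\xi,\xi)\in H^1_{\mathcal M}(\mathbb Q,\mathbb Q(1))=\mathbb Q^\times\otimes\mathbb Q.$$

If $v$ comes from cohomology relative to $\Delta_0\smallsetminus F$, then the cup product comes from cohomology relative to the boundary of $W$. It then involves only $w|_U$ and the part of $W$ over $A'$. Pushing forward to $A'$ gives
$$\sigma(v,w)=\{p_1^*\rho v,\ p_2^*\rho(w|_U)\}_c.\tag{3}$$

*Claim. In absolute Hodge cohomology, and in $\ell$-adic cohomology over $\mathbb Q_q^{\rm ur}$ for primes $q\neq p,\ell$, the value $\sigma(v,v)$ is the same for all $v$ with $\partial v=\mathrm{cl}_F(Z)$.*

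Two such $v$ differ by a class $\eta$ defined on all of $\overline M$. By the projection formula,
$$\sigma(v,\eta)=\pm\operatorname{tr}_{\overline M}(Z'\cup\eta),\qquad Z'=\sum_W m_W\,q_{2*}\big((q_1^!Z)_c\big).$$
Here $(q_1^!Z)_c$ is the part of the refined pullback supported on $W_c$.

The $(r-1)$-dimensional cycle $Z'$ is homologically trivial. To see this, apply the same formula in Betti cohomology, with $v=\gamma$ and $\eta\in H^{2r-2}(\overline M)$. By the Betti version of (3), $\int_{Z'}\eta$ depends linearly on $\rho(\eta|_U)\in H^2(A,V)$. This group is zero by (1).

The real absolute Hodge class of $Z'$ therefore vanishes, by the weight remark in Step 1. Its $\ell$-adic class over $\mathbb Q_q^{\rm ur}$ also vanishes. Indeed, that class extends over $\mathbb Z_q^{\rm sh}$, and $H^*(\overline M_{\mathbb Z_q^{\rm sh}})=H^*(\overline M_{\overline{\mathbb Q}})$ because $\overline M$ is smooth and proper.

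Thus $\sigma(v,\eta)=0$. Symmetrically $\sigma(\eta,v)=0$, and the claim follows.

**Step 4. The symbol is a $p$-unit.** Let $q\ne p$ be prime, and choose $\ell\neq q$. The cycle $Z$ extends over $\mathbb Z_q^{\rm sh}$ with support in $F$. Its class vanishes in $H^{2r}(\overline M_{\mathbb Z_q^{\rm sh}})$. So there is an $\ell$-adic class $v$ on $(\overline M\smallsetminus F)_{\mathbb Z_q^{\rm sh}}$ with $\partial v=\mathrm{cl}_F(Z)$.

The class $\partial_c(q_1^*v\cup q_2^*v)$ then comes from
$$H^{4r-1}(W_{\mathbb Z_q^{\rm sh}})=H^{4r-1}(W_{\overline{\mathbb F}_q}),$$
which is zero because the special fibre has dimension $2r-1$. By the claim, $\sigma(\xi,\xi)$ has zero Kummer class over $\mathbb Q_q^{\rm ur}$. That class is its $q$-adic valuation. Hence
$$\log|\sigma(\xi,\xi)|\in\mathbb Q\log p.$$

**Step 5. Varying $p$.** By the claim, $\log|\sigma(\xi,\xi)|=\sigma(\gamma,\gamma)$. We have $\rho\gamma=\sum_fx_{i_0,f}\gamma_f$. So (3) and Proposition 5.4 give, for every prime $p$,
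$$b_p:=\kappa\sum_fx_{i_0,f}^2\,c_f\,\langle f,f\rangle\,a_p(f)\ \in\ \mathbb Q\log p.$$
The $a_p(f)$ lie in a fixed number field, so the $b_p$ span a finite-dimensional $\mathbb Q$-vector space. The numbers $\log p$ are linearly independent over $\mathbb Q$. Hence $b_p=0$ for all but finitely many $p$.

The functions $p\mapsto a_p(f)$ are linearly independent on any cofinite set of primes. This follows from Chebotarev's theorem, since the associated Galois representations are irreducible and pairwise nonisomorphic. Therefore $x_{i_0,f}^2\,c_f=0$ for every $f$. Lemma 5.2 completes the proof. ∎

**Proof of Theorem A.** By Lemma 2.1, $N_k=0$ for even $k\le8$. For odd $k\le 7$ we have $s_{2k}=0$. So Proposition 4.1 gives part 1.

Let $k$ be odd. For a rational class in $N_k$, the set of $f$ with nonzero coordinate is Galois stable, because the Hecke action is defined over $\mathbb Q$. By Proposition 6.1, the map to $\mathrm{CH}^r(\overline M_n)$ induced by $\delta$ is therefore injective on the sum of those $N_k\otimes\mathsf M_k$ with $k$ odd and H($k$) true.

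If $m\ge9$, this sum contains $N_9\otimes\mathsf M_9\ne0$. This proves part 2.

Under the hypothesis of part 3, the terms with $k$ even vanish by Lemma 2.1. So
$$\delta:\bigoplus_{k\le m,\ k\text{ odd}}N_k\otimes\mathsf M_k\ \xrightarrow{\ \sim\ }\ \mathcal K^r_n,\tag{4}$$
and $\mathcal K_n^r$ injects into Chow. The kernel of $\widetilde R^r\to R^r$ lies in $\mathcal K^r_n$, so it is zero. The dimension formula follows from (4). ∎

## 7. The invariance conjecture

By [FSZ, §3.1], $\mathfrak r_1$ is, up to a nonzero factor, pullback along all the one-edge gluing maps. Each $\mathfrak r_l$ is this pullback times a polynomial in $\psi$ classes. Let $I\subset R^r(\overline M_n)$ and $I_H\subset H^{2r}(\overline M_n)$ be the kernels of this pullback. The conjecture for $(2,n,r)$ says that $I=0$.

Put $k=n+4-r\ge2$, and let $G^*$ be $H^*(C^n)$ modulo the ideal generated by the diagonal classes.

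**Lemma 7.1.** The trivial representation occurs in $G^q$ exactly when $q=0$, or $q=2$ and $n\ge1$. For $a\ge1$, the representation $V_a$ occurs in $G^q$ exactly when $q=2a\le n$.

*Proof.* In $G^*$ we have $\theta_{ij}=-o_i-o_j$ and $o_io_j=0$. We also have $v_io_j=-v_jo_i$ for $v\in H^1(C)$. So $G^*$ is spanned by traceless tensors in copies of $H^1(C)$, multiplied by at most one $o_l$.

Applying the last relation three times gives $v_iw_jo_l=w_iv_jo_l$. So terms containing an $o_l$ contribute only symmetric powers of $H^1(C)$. This proves necessity.

Conversely, $(G^2)^{\mathrm{Sp}}$ has dimension $n$. The degree $2a$ part of the ideal is a quotient of copies of $H^{2a-2}(C^n)$, so it contains no $V_a$. ∎

**Proof of Theorem B.**

*Homologically trivial classes.* By (I1), elements of $\mathcal K_n^r$ vanish on the boundary divisors with no genus two vertex. The map $\delta$ commutes with pullback to the rational tail divisors, since their gluing maps lie over $\overline{\mathcal M}_2$. The isomorphism (4) applies to the genus two factors of those divisors, in all the degrees that occur.

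The kernel of $H^{2r-4}(C[n])\to\bigoplus_I H^{2r-4}(D_I)$ is dual to $G^{2k-4}$. By (4) and Lemma 7.1,
$$I\cap\mathcal K_n^r\ne0\iff k\text{ is odd and }9\le k\le r.\tag{5}$$

*Cohomology classes.* By Poincaré duality, $I_H$ is dual to the pure part of $H^{2k-2}(\mathcal M_{2,n})$. This is the pure cohomology of the fibre power $\mathcal C^n$ over $\mathcal M_2$, modulo the Gysin images of the diagonals.

The space $\mathcal M_2$ is affine of dimension three, and local systems of odd weight have no cohomology on it. By (I1), the even cohomology of $\mathcal C^n$ is therefore the direct sum of its tautological part and its part of Leray degree two. Gysin maps and tautological correspondences preserve both summands, and act on them through their action on fibres. Hence, up to twist,
$$I_H^\vee=(G^{2k-2})^{\mathrm{Sp}}\ \oplus\ W_{2k-2}H^2(\mathcal M_2,G^{2k-4}).\tag{6}$$
By (I4), $H^2(\mathcal M_2,\mathbb V_\lambda)$ has nonzero pure part exactly when $\lambda=(a,a)$ with $a$ even and $s_{2a+4}\ge2$. Lemma 7.1 gives
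$$I_H\neq0\iff(k=2\text{ and }n\ge1)\ \text{ or }\ (k\text{ is even and }12\le k\le r).\tag{7}$$
The cases in (5) and (7) together are exactly those listed in Theorem B. It remains to show that $I\to I_H$ is surjective.

*Classes in $I_H$ are tautological.* By weights, such a class comes from $H_c^{2r}(\mathcal M_{2,n})$, hence from $H_c^{2r}(M_n^{rt})$. All Leray degrees in the latter group are even and at least $3$, hence at least $4$. So the restriction of the class to $M_n^{ct}$ lies in the pure part of $H^4(A,\mathbb A^{2r-4})$.

This pure part vanishes by (I4) and Lemma 2.1. The class is therefore pushed forward from $\overline{\mathcal M}_{1,n+2}$. By (I1), it is the class of some $\alpha\in R^r(\overline M_n)$.

*Correcting the lift.* By (I1), $\alpha$ vanishes in Chow on the boundary divisors with no genus two vertex. Let $q_1,q_2:\overline M_{2n}\to\overline M_n$ forget complementary sets of markings. Then $q_1^*\alpha$ annihilates every cycle lying over $\partial\overline{\mathcal M}_2$.

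Choose a graded equivariant projector of $H^*(C^n)$ onto the common kernel of the restrictions to the diagonals. Write it as a polynomial $\epsilon$ in the $o_i$ and $d_{ij}$ on $2n$ points, and put
$$\alpha'=q_{2*}(\epsilon\cdot q_1^*\alpha)\in R^r(\overline M_n).$$
The transpose of $\epsilon$ induces the identity on $G^*$, hence on (6). So $\alpha'$ and $\alpha$ have the same cohomology class.

The class $\alpha'$ vanishes on the divisors over $\partial\overline{\mathcal M}_2$, by the annihilation property of $q_1^*\alpha$. Each rational tail divisor maps into a diagonal of $\mathcal C^n$. The restriction of $\epsilon$ to that diagonal vanishes fibrewise, and hence in Chow over $\mathcal M_2$ by Proposition 3.1. On the preimage of the divisor under $q_2$, the class $\epsilon$ is thus represented by a cycle over $\partial\overline{\mathcal M}_2$, which $q_1^*\alpha$ annihilates. Therefore $\alpha'\in I$. ∎

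## References

* [AL] D. Arcara, Y.-P. Lee, *Tautological equations in genus 2 via invariance conjectures*, arXiv:math/0502488.
* [BW] J. Bergström, T. Wennink, *Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves*, arXiv:2603.26962.
* [Bo] A. Borel, *Stable real cohomology of arithmetic groups II*, in Manifolds and Lie Groups, Birkhäuser, 1981.
* [BuW] J. I. Burgos, J. Wildeshaus, *Hodge modules on Shimura varieties and their higher direct images in the Baily–Borel compactification*, Ann. Sci. ENS 37 (2004).
* [CKPPPS] S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, J. Schmitt, *A new tautological relation on $\overline{\mathcal M}_{2,14}$ in cohomology*, arXiv:2611.17536.
* [CLS] S. Canning, H. Larson, J. Schmitt, *The Gorenstein property and Pixton's conjecture for compact type moduli*, arXiv:2607.02249.
* [CH] A. Corti, M. Hanamura, *Motivic decomposition and intersection Chow groups I*, Duke Math. J. 103 (2000).
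* [DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).
* [FSZ] C. Faber, S. Shadrin, D. Zvonkine, *Tautological relations and the r-spin Witten conjecture*, arXiv:math/0612510.
* [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
* [FM] W. Fulton, R. MacPherson, *A compactification of configuration spaces*, Ann. of Math. 139 (1994).
* [GM] A. Ghitza, A. McAndrew, *Experimental evidence for Maeda's conjecture on modular forms*, Tbilisi Math. J. 5 (2012), 55–69.
* [Ha] G. Harder, *Eisensteinkohomologie und die Konstruktion gemischter Motive*, Lecture Notes in Math. 1562, 1993.
* [Hs] M. Harris, *Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes*, J. Differential Geom. 32 (1990).
* [J] F. Janda, *Relations on $\overline M_{g,n}$ via equivariant Gromov–Witten theory of $\mathbb P^1$*, Algebr. Geom. 4 (2017).
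* [K] S. Keel, *Intersection theory of moduli space of stable n-pointed curves of genus zero*, Trans. AMS 330 (1992).
* [La] R. Langlands, *Euler Products*, Yale University Press, 1971.
* [Lee] Y.-P. Lee, *Invariance of tautological equations I: conjectures and applications*, arXiv:math/0604318.
* [MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge University Press, 1995.
* [PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. AMS 28 (2015).
* [P1] D. Petersen, *The structure of the tautological ring in genus one*, Duke Math. J. 163 (2014).
* [P2] D. Petersen, *Cohomology of local systems on the moduli of principally polarized abelian surfaces*, arXiv:1310.2508.
* [P3] D. Petersen, *Tautological rings of spaces of pointed genus two curves of compact type*, arXiv:1310.7369.
* [Pi] A. Pixton, *Conjectural relations in the tautological ring of $\overline{\mathcal M}_{g,n}$*, arXiv:1207.1918.
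* [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
* [Sh] G. Shimura, *On the periods of modular forms*, Math. Ann. 229 (1977).
* [T] M. Tavakol, *The tautological ring of the moduli space $M_{2,n}^{rt}$*, IMRN (2014).
* [V] D. Vogan, *The algebraic structure of the representations of semisimple Lie groups I*, Ann. of Math. 109 (1979).
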